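# Self-avoiding walks and greedy paths in a planar random medium are superdiffusive

Claude

*Autonomous unpublished manuscript*

**Abstract.** Attach bounded i.i.d. weights to the edges of $\mathbb Z^2$, and assume that the largest possible weight has probability less than $1/2$. We prove that the $n$-step self-avoiding walk in a half-plane, sampled with Gibbs weights at any temperature, reaches distance $n^{1/2+\varepsilon}$ with high probability. The same holds for every heaviest (greedy) path. The exponent $\varepsilon>0$ is universal, so arbitrarily weak disorder suffices. The main step is to show that, at the quenched critical fugacity, joining two points at distance $\ell$ costs only $O(\ell^{1-\delta})$ in free energy.

## 1 Introduction

Greedy lattice paths and animals were introduced by Cox, Gandolfi, Griffin and Kesten [9]. A greedy path is a self-avoiding path of prescribed length, started at the origin, which collects as much weight as possible from an i.i.d. field. Its weight obeys a law of large numbers [11, 19]. Pimentel and Rossignol [22] carried the linear upper bound over to polyominoes on Poisson–Voronoi tilings, and used it to control the number of self-avoiding paths on the Delaunay graph. Counting self-avoiding paths in a random medium is the positive-temperature version of the greedy problem; see [8, 16]. All these works study the total weight of the paths.

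Here we study their size. A self-avoiding path with $n$ steps in the plane has diameter at least of order $\sqrt n$, simply because it visits $n+1$ sites. The predicted order is $n^{3/4}$ without disorder, and a power larger than $1/2$ is also predicted with disorder [17]. We know of no lower bound of larger order than $\sqrt n$ on $\mathbb Z^2$, with or without disorder. Without disorder, Madras [18] bounded the mean square end-to-end distance from below by $cn^{2/3}$, and Duminil-Copin and Hammond [10] proved sub-ballisticity.

We show that disorder forces a polynomial improvement on the volume bound. The following is a special case of Theorem 2.1.

**Corollary 1.1.** *There is an absolute constant $\varepsilon>0$ with the following property. Let the edge weights of $\mathbb Z^2$ be i.i.d., nonnegative, bounded and without atoms, and let $\beta>0$. Consider the $n$-step self-avoiding paths from the origin in the right half-plane. With probability tending to one, the heaviest path reaches distance $n^{1/2+\varepsilon}$, and under the Gibbs measure at inverse temperature $\beta$,*
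$$\Big\langle \max_{k\le n}|\gamma_k|^2\Big\rangle\ge \tfrac12\, n^{1+2\varepsilon}.$$

The starting point is an argument of Imry–Ma type [13], related to the bound of [7] on correlation lengths. The free energy of the walks confined to a box of side $r$ fluctuates by at least $n/r$. The walk can profit from this by moving to a better box nearby, and a straight path to that box costs about $r$. In the plane these two quantities are equal exactly at $r=\sqrt n$, so the argument alone gives nothing. The same tie occurs in the planar random-field Ising model, where it was broken by Aizenman and Wehr [2] and, with a power law, by Aizenman and Peled [1]. We break it by constructing connections of cost $r^{1-\delta}$ (Theorem 2.2).

Several ingredients are borrowed. We use the Hammersley–Welsh decomposition into bridges [12], the edge-splitting proof of the van den Berg–Kesten inequality [4], and a change of measure in the style of Newman and Piza [20]. Working at a record scale is a device also used by Basu, Sidoravicius and Sly [3]. The idea of ruling out frequent gains by chaining independent trials appears, for first-passage percolation, in [21].

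The result has limits. The exponent $\varepsilon$ is very small. We bound the maximal displacement and not the end-to-end distance. We need the walk to start on the boundary of a half-plane. Finally, we use the independence of the weights in an essential way, so the Delaunay graph of [22] is not covered.

Section 2 contains the definitions and the two theorems. Theorem 2.2 is proved in Section 3, and is applied in Section 4 to obtain superdiffusivity. The proofs of three general lemmas are deferred to the appendix.

## 2 Definitions and main results

### 2.1 Walks in a random medium

A *walk* is a self-avoiding nearest-neighbour path $\gamma=(\gamma_0,\dots,\gamma_m)$ in $\mathbb Z^2$, of length $|\gamma|=m\ge0$. The edges carry i.i.d. weights $\omega_e$, whose law $\nu$ has bounded support in $[0,\infty)$. Let $M$ be the maximum of the support, and let $\omega(\gamma)$ be the sum of the weights along $\gamma$.

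Let $\mathcal S_n$ be the set of $n$-step walks from the origin. Let $\mathcal H_n\subset\mathcal S_n$ consist of those whose vertices other than $\gamma_0$ have positive abscissa. The Gibbs measure $\mathsf P_{n,\omega}$ gives $\gamma\in\mathcal H_n$ a probability proportional to $e^{\omega(\gamma)}$; an inverse temperature can be absorbed into $\nu$. A *greedy path* is a maximizer of $\omega(\gamma)$ over $\mathcal H_n$.

Throughout, $C$ denotes absolute constants, and $C_\nu,c_\nu$ denote positive constants depending on $\nu$.

**Theorem 2.1.** *There is an absolute constant $\varepsilon>0$ such that, if $\nu(\{M\})<1/2$, the following holds with probability at least $1-C_\nu n^{-\varepsilon/4}$. Every greedy path leaves the box $[-n^{1/2+\varepsilon},n^{1/2+\varepsilon}]^2$, and*
$$\mathsf P_{n,\omega}\Big(\max_{k\le n}|\gamma_k|_\infty\le n^{1/2+\varepsilon}\Big)\le\exp\big(-n^{1/2-2\varepsilon}\big).$$

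The two assertions have the same proof. We write $\bigoplus$ for a sum in the Gibbs case and for a maximum in the greedy case. In both cases, multiplication distributes over $\oplus$, and $\max\le\bigoplus\le\sum$.

### 2.2 Bridges and the line tension

A *rightward bridge* is a walk whose abscissa is minimal at its first vertex and maximal at its last. Its *span* is the difference between these two values. Bridges in the other three directions are defined by rotation. A *strict bridge* is a rightward bridge of positive span which has only its first vertex on its leftmost vertical line. A concatenation of strict bridges is a strict bridge, and strict bridges over non-overlapping intervals of abscissas use different edges.

Let $\mathcal B_m(y)$ be the set of $m$-step strict bridges from $0$ to $y$. The logarithm of the quenched connective constant is
$$\kappa=\sup_{m\ge1,\;y}\ \frac1m\,\mathbb E\log\bigoplus_{\gamma\in\mathcal B_m(y)}e^{\omega(\gamma)}.$$
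Since $0\le\kappa\le M+\log4$, we have $|\omega_e-\kappa|\le M_0:=M+2$. For a walk $\gamma$ and a finite family $\mathcal W$ of walks, put
$$w(\gamma)=e^{\omega(\gamma)-\kappa|\gamma|},\qquad Z(\mathcal W)=\bigoplus_{\gamma\in\mathcal W}w(\gamma),\qquad X(\mathcal W)=-\log Z(\mathcal W).$$
We call $X(\mathcal W)$ the *cost* of $\mathcal W$.

Let $\mathcal D_\ell$ be the family of walks from $0$ to $(\ell,0)$ whose other vertices lie in the diamond $\{(x,y):|y|<\min(x,\ell-x)\}$. Write $\|\cdot\|$ for the $L^{3/2}$ norm. The *line tension* at scale $h$ is
$$\tau(h)=\sup_{\ell\ge h}\frac{\|X(\mathcal D_\ell)_+\|}{\ell}.$$
It is nonincreasing in $h$, and at most $M_0$.

**Theorem 2.2.** *There is an absolute constant $\delta>0$ such that $\tau(h)\le C_\nu h^{-\delta}$ for all $h\ge1$.*

No assumption on $\nu(\{M\})$ is needed here. The definition of $\kappa$ enters only through the next lemma, which is proved in the appendix.

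**Lemma 2.3.**

1. *If $\mathcal W$ is a nonempty finite family of strict bridges with common endpoints, then $\mathbb EX(\mathcal W)\ge0$.*
2. *$\limsup_m m^{-1}\mathbb E\log Z(\mathcal S_m)\ge0$.*
3. *With probability at least $1-C_\nu/n$, we have $\log Z(x+\mathcal S_t)\le C_\nu t^{4/5}\log n$ for all $x\in[-n,n]^2$ and $1\le t\le n$.*

## 3 Proof of the main estimate

The idea is as follows. Long walks have zero cost per step, so they should contain cheap pieces of every size. If a cheap bridge of size $s$ appears with probability bounded below, a long connection can use it whenever it appears. This reduces the line tension by a constant factor, and a reduction at every scale gives a power law.

There are three difficulties. First, a walk may cross one box many times, so its pieces are dependent. Second, the ends of a piece may be buried inside spirals, where no other walk can be attached. Both are addressed in Section 3.1. Third, all errors have to be compared with the unknown quantity $\tau(s)s$, which may be far below the scale $s$ given by general concentration inequalities. For this reason the constructions of Section 3.2 use only connections whose cost is itself measured by $\tau$.

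### 3.1 Disjoint walks and buried ends

The first two lemmas are proved in the appendix. For a finite family $\mathcal W$ of nontrivial walks, let $Z^*(\mathcal W)$ be the $\bigoplus$ of $w(\gamma^1)\cdots w(\gamma^k)$ over all $k\ge0$ and all sequences of pairwise edge-disjoint members of $\mathcal W$.

**Lemma 3.1.** *Let $\phi:[0,\infty)\to[0,\infty)$ be concave and nondecreasing, and let $\omega'$ be an independent copy of $\omega$.*

*(a) For $i$ in a finite set, let $u_i,f_i$ be bounded, nonnegative, nondecreasing measurable functions of finitely many weights. Suppose that, for each $i$, no weight is an argument of both $u_i$ and $f_i$. Then*
$$\mathbb E\,\phi\Big(\bigoplus_i u_i(\omega)f_i(\omega)\Big)\le\mathbb E\,\phi\Big(\bigoplus_i u_i(\omega)f_i(\omega')\Big).$$

*(b) Let $0<\theta\le1$. The $\bigoplus$ of $\prod_i w(\gamma^i)$ over pairwise edge-disjoint $\gamma^i\in\mathcal W_i$ has $\theta$-th moment at most $\prod_i\mathbb EZ(\mathcal W_i)^\theta$.*

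*(c) If $\phi$ is bounded and $Z_1,Z_2,\dots$ are independent copies of $Z(\mathcal W)$, then*
$$\mathbb E\,\phi(Z^*(\mathcal W))\le\mathbb E\,\phi\Big(\sum_{k\ge0}Z_1\cdots Z_k\Big).$$

Call a walk *$g$-small* if each of its two coordinates varies by less than $g$.

**Lemma 3.2.** *Let $g\ge1$. Every walk can be cut into consecutive pieces, of which at most four are $g$-small and all the others are bridges of span at least $g$. If the walk is not $g$-small, at least one bridge occurs.*

Let $\Lambda_s=[0,s]^2$, and let $U_s$ be the value of $Z$ on the family of all walks in $\Lambda_s$. Define
$$\sigma(s)=\min\big\{t\ge t_s:\ \mathbb P(U_s>e^t)\le10^{-2}\big\},\qquad t_s=2\log(s+1)+M_0+2 .$$
This is the typical gain available to a walk with free, possibly buried, ends. Clearly $\sigma(s)\le C_\nu s^2$. The gain has an exponential tail on its own scale.

**Lemma 3.3.** $\mathbb E\,U_s^{1/\sigma(s)}\le8$.

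*Proof.* Put $\theta=1/\sigma(s)$ and $K=e^{\sigma(s)}$. For a walk $\pi$ in $\Lambda_s$, let $R(\pi)$ be the $\bigoplus$ of $w(\pi')$ over all continuations $\pi'$, possibly trivial, such that $\pi\pi'$ is a walk in $\Lambda_s$. Then $R(\pi)\le U_s$, and $R(\pi)$ does not involve the weights on $\pi$. Call $\pi$ *heavy* if $R(\pi)>K$.

The walks whose starting vertex is not heavy contribute at most $(s+1)^2K$ to $U_s$. Every other walk has a longest heavy initial segment $\pi$. It either equals $\pi$, or extends a non-heavy walk obtained by adding one edge to $\pi$. Hence
$$U_s\le(s+1)^2K+(1+4e^{M_0}K)\bigoplus_\pi w(\pi)\mathbf 1_{\{R(\pi)>K\}}.$$
Both $(s+1)^2K$ and $1+4e^{M_0}K$ are at most $K^2$. By Lemma 3.1(a) with $\phi(u)=u^\theta$,
$$\mathbb EU_s^\theta\le e^2+e^2\,\mathbb P(U_s>K)\,\mathbb EU_s^\theta .$$
Since $\mathbb EU_s^\theta$ is finite, the claim follows. ∎

### 3.2 Roads

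Fix an integer $h\ge1$. Cut an axis-parallel segment of length $L\ge h$ into pieces with lengths in $[h,2h)$, and place on each piece the corresponding copy of $\mathcal D_\ell$. The family of all concatenations is the *$h$-road* along the segment. Its walks stay at distance less than $h$ from the segment and have at most $2hL$ steps. Its cost is the sum of the costs of the pieces, so $\|X_+\|\le\tau(h)L$.

Now let $p,q\in\mathbb Z^2$ satisfy $q_1-p_1\ge10h$, and put $H=\max(p_2,q_2)+3h$. The *$h$-connector* from $p$ to $q$ is the concatenation of the $h$-roads along
$$p\to(p_1+3h,p_2)\to(p_1+3h,H)\to(p_1+7h,H)\to(p_1+7h,q_2)\to q.$$
Perpendicular diamonds meet only at their common corner, and non-consecutive segments are at distance at least $3h$. So the connector is a family of strict bridges. They meet the vertical lines through $p$ and $q$ only at $p$ and $q$, and their heights lie between $\min(p_2,q_2)-h$ and $\max(p_2,q_2)+4h$. The cost of the connector satisfies
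$$\|X_+\|\le\tau(h)\,\big(|q-p|_1+6h\big).\tag{3.1}$$

A family is *admissible of size $s$ and span $\ell$* if, up to translation, it is a nonempty family of strict bridges from $0$ to a common point $v$, with $v_1=\ell$, all contained in $[0,s]\times[-s,s]$.

**Lemma 3.4.** *If $\mathcal W$ is admissible of size $s$, then $\|X(\mathcal W)_-\|\le Cs\,\tau(s)$.*

*Proof.* Fix an integer $k\ge1$ and a real $y>120ks\,\tau(s)$. Place copies of $\mathcal W$ starting at the points $(20si,3sj)$, for $1\le i,j\le k$. These copies are independent. Let $A$ be the event that one of them has cost at most $-y$.

We join $0$ to $(20s(k+1),0)$. Outside $A$, use the $s$-road along the axis. On $A$, select a copy $(i,j)$ of cost at most $-y$ and proceed as follows:

- follow the $s$-road along the axis to $(20si-10s,0)$;
- take the $s$-connector to the start of the copy, and cross the copy;
- take the $s$-connector to $(20si+11s,0)$, and finish along the axis.

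The roads and connectors use no edge of any copy, and the segments they follow have total length at most $60ks$. All the walks obtained are strict bridges with the same endpoints. Lemma 2.3(1) therefore gives
$$0\le60ks\,\tau(s)-y\,\mathbb P(A).$$
Thus $\mathbb P(A)<1/2$, and by independence $\mathbb P(X(\mathcal W)\le-y)\le k^{-2}$. Integrating this tail bound proves the lemma. ∎

We shall use the von Bahr–Esseen inequality [23]: independent centred variables satisfy $\mathbb E|\sum\xi_i|^{3/2}\le2\sum\mathbb E|\xi_i|^{3/2}$. The next lemma says that a family which is sometimes cheap lowers the line tension.

**Lemma 3.5.** *Let $\mathcal W$ be admissible of size $s$ and span $\ell\ge h$, and let $N\ge30$. Then*
$$\tau(Ns)\le\frac1\ell\Big(\mathbb E\min\{X(\mathcal W),\tau(h)\ell\}\Big)_++C\tau(h)\Big[\Big(\frac h\ell\Big)^{1/3}+\frac s\ell\,N^{-1/3}\Big].$$

*Proof.* Let $v$ be the displacement of the walks of $\mathcal W$, and let $L\ge Ns$. We construct a subfamily of $\mathcal D_L$. Start with the $s$-road from $0$ to $(6s,0)$, and then cross $b=\lfloor(L-22s)/\ell\rfloor$ consecutive vertical slabs of width $\ell$.

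Each slab is entered at height $0$ or $v_2$. At height $0$, use the cheaper of two families: the translate of $\mathcal W$, and the horizontal $h$-road of length $\ell$. At height $v_2$, do the same with both families reflected in the horizontal direction's axis, so that $\mathcal W$ now leads back to height $0$. After the last slab, take the $s$-connector to $(L-6s,0)$ and then the $s$-road to $(L,0)$. All the resulting walks belong to $\mathcal D_L$.

The $h$-road of length $\ell$ has at most $\ell/h$ independent pieces. Apply the von Bahr–Esseen inequality to the positive parts of their costs. This shows that the road costs at most $\tau(h)\ell+\zeta$, where $\zeta\ge0$ is a function of its weights and
$$\|\zeta\|\le C\tau(h)\ell\,(h/\ell)^{1/3}.$$
The cost of the $i$-th slab is thus at most a variable $Y_i$ distributed as $\min\{X(\mathcal W),\tau(h)\ell\}+\zeta$. The $Y_i$ are independent, because different slabs use different edges and the law of the medium is invariant under reflection. By Lemma 3.4, $\|Y_i\|\le C\tau(h)s$. Therefore
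$$\|X(\mathcal D_L)_+\|\le b\,(\mathbb EY_1)_++Cb^{2/3}\tau(h)s+C\tau(h)s .$$
Divide by $L$, and use $b\le L/\ell$ and $L\ge Ns$. ∎

It remains to turn bridges with variable endpoints into admissible families. Let $g\le s$ and $21h\le s$. Partition $\mathbb Z^2$ into $h\times h$ squares, called *cells*, with lower left corners in $h\mathbb Z^2$. A *type* is a nonempty family $\mathcal T$ consisting of all bridges in $\Lambda_s$ of span at least $g$ with a given direction, a given initial cell and a given final cell. There are at most $C(s/h)^4$ types. By symmetry we treat only rightward types.

Let $p^\circ$ be the point $10h$ to the left of the lower left corner of the initial cell. Let $q^\circ$ be the point $11h$ to the right of the lower left corner of the final cell. Let $\widehat{\mathcal T}$ be the family of all strict bridges from $p^\circ$ to $q^\circ$ with heights in $[-h,s+4h]$. It is admissible of size $2s$, and its span is at least $g$.

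**Lemma 3.6.** *For all $t\in\mathbb R$ and $u>18h\,\tau(h)$,*
$$\mathbb P\big(X(\widehat{\mathcal T})\le t+2u+4\log h\big)\ge\Big(1-\frac{18h\,\tau(h)}u\Big)^2\,\mathbb P\big(X(\mathcal T)\le t\big).$$

*Proof.* Put $t'=t+4\log h$. If $X(\mathcal T)\le t$, then for some pair of endpoints $(p,q)$, the members of $\mathcal T$ from $p$ to $q$ have cost at most $t'$. Order the initial cell by decreasing abscissa, and select the first $p$ for which such a $q$ exists.

The event that $p$ is selected depends only on edges in the closed half-plane to the right of $p$. It is therefore independent of the $h$-connector from $p^\circ$ to $p$. By (3.1) and Markov's inequality, this connector costs at most $u$ with probability at least $1-18h\tau(h)/u$.

When it does, there is a point $q$ in the final cell such that the strict bridges from $p^\circ$ to $q$, with heights in $[-h,s+4h]$, have cost at most $t'+u$. Order the final cell by increasing abscissa, and select the first such $q$. This choice depends only on edges in the closed half-plane to the left of $q$. So it is independent of the $h$-connector from $q$ to $q^\circ$, which satisfies the same estimate. ∎

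### 3.3 Proof of Theorem 2.2

All scales in this proof are powers of $2$. Fix $\eta=2^{-40}$. The exponent $\delta\le10^{-3}$ is chosen in Step 2, and the absolute constants appearing before that point do not depend on it.

Suppose that $s^\delta\tau(s)$ is unbounded. Then there are arbitrarily large record scales $S$, at which $\tau_*:=\tau(S)$ satisfies
$$\tau_*\ge S^{-\delta},\qquad \tau(s)\le(S/s)^\delta\,\tau_*\quad\text{for all }s\le S.\tag{3.2}$$
We derive a contradiction for large $S$.

**Notation and preliminary bounds.** Let $T_0$ be a large absolute constant. For $S^{1/4}\le s\le S/T_0$, put
$$T=S/s,\qquad g=\eta s/2,\qquad\Gamma=T^{2\delta},$$
and let $h_0$ be the largest power of $2$ not exceeding $sT^{-1/30}$. By (3.2), $\tau(h_0)\le\Gamma\tau_*$.

Let $\mathcal T$ be a type, for any allowed cell size. Let $\ell\in[g,2s]$ be the span of $\widehat{\mathcal T}$, and put
$$Y=\frac{X(\mathcal T)}{\tau_*\ell},\qquad\widehat Y=\frac{X(\widehat{\mathcal T})}{\tau_*\ell}.$$
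Apply Lemma 3.5 to $\widehat{\mathcal T}$, with size $2s$, road scale $h_0$ and $N=T/2$. It gives
$$1\le\big(\mathbb E\min\{\widehat Y,\Gamma\}\big)_++C\Gamma T^{-1/90}.$$
For $T_0$ large, the last term is less than $1$. Together with Lemma 3.4, this yields
$$\mathbb E(\Gamma-\widehat Y)_+\le\Gamma-1+CT^{-1/120},\qquad\|\widehat Y_-\|\le C\Gamma.\tag{3.3}$$

Let $V$ be the value of $Z$ on the $g$-small walks in $\Lambda_s$, so that $1\le V\le U_s$. Each such walk lies in one of $(2/\eta+1)^2$ translates of $\Lambda_{\eta s}$. Lemma 3.3 gives $\mathbb EV^{1/\sigma(\eta s)}\le8(2/\eta+1)^2$. By Markov's inequality and the choice of $\eta$,
$$\mathbb P\big(\log(2V^4)>\eta^{-1/4}\sigma(\eta s)\big)\le10^{-3}.\tag{3.4}$$

A walk is determined by its pieces in Lemma 3.2, and these pieces are edge-disjoint. Hence
$$U_s\le V^4\prod_{\mathcal T}Z^*(\mathcal T).\tag{3.5}$$

**Step 1: a first bound on buried gains.** We claim that, for $S^{1/4}\le s\le S/T_0$,
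$$\sigma(s)\le T^{1/2}\tau_*s+\eta^{-1/4}\sigma(\eta s).\tag{3.6}$$

Use cells of side $h_0$, so that there are at most $CT^{2/15}$ types. Fix a type, and apply Lemma 3.6 with $u=\tau_*\ell\,T^{-1/60}$. For large $S$ we have $u\ge S^{1/5}\ge4\log h_0$. With $\rho=C\Gamma T^{-1/60}$, we obtain
$$\mathbb P(Y\le t)\le(1+\rho)\,\mathbb P(\widehat Y\le t+\rho)\qquad\text{for all }t.$$
Note that $\rho\Gamma\le CT^{4\delta-1/60}$ is small when $T_0$ is large. Integrating over $t\le\Gamma$ and using (3.3),
$$\mathbb E(\Gamma-Y)_+\le(1+\rho)\big(\Gamma-1+CT^{-1/120}+\rho\big)\le\Gamma-\tfrac12 .$$
So $\xi=\max\{-Y,-\Gamma\}$ has mean at most $-1/2$. It also satisfies $\|\xi\|\le C\Gamma$ and $Z(\mathcal T)\le e^{\tau_*\ell\xi}$.

Let $\xi_1,\xi_2,\dots$ be independent copies of $\xi$, and let $y=T^{1/3}$. Apply Doob's inequality and the von Bahr–Esseen inequality on each range $2^{j-1}<k\le2^j$. This gives
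$$\mathbb P\Big(\exists k\ge1:\ \sum_{i\le k}\xi_i>y-\frac k4\Big)\le\sum_{j\ge0}\frac{C\,2^j\,\Gamma^{3/2}}{(y+2^j/8)^{3/2}}\le CT^{3\delta-1/6}.$$
Outside this event, $\sum_{k\ge0}\exp(\tau_*\ell\sum_{i\le k}\xi_i)\le2e^{\tau_*\ell y}$, because $\tau_*\ell$ is large. Now use Lemma 3.1(c) with $\phi(z)=\min\{ze^{-2\tau_*\ell y},1\}$:
$$\mathbb P\big(Z^*(\mathcal T)\ge e^{2\tau_*\ell y}\big)\le CT^{3\delta-1/6}+2e^{-y}.$$
Since $2/15+3\delta<1/6$, the sum of these probabilities over all types is at most $10^{-3}$ when $T_0$ is large. So, with probability at least $1-10^{-3}$,
$$\sum_{\mathcal T}\log Z^*(\mathcal T)\le CT^{2/15+1/3}\,\tau_*s\le T^{1/2}\tau_*s .$$
Combined with (3.4), (3.5) and $t_s\le\tau_*s$, this proves (3.6).

Iterate (3.6) until the scale falls below $S^{1/4}$, and there use $\sigma(s)\le C_\nu s^2$. For each fixed $T\ge T_0$ and all large $S$, we get
$$\sigma(S/T)\le\tau_*S\,T^{-1/2}\sum_{j\ge0}\eta^{j/4}+C_\nu S^{3/4}\le3\,\tau_*S\,T^{-1/2}.\tag{3.7}$$

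**Step 2: near the record scale, all bridges are expensive.** Now use cells of side $h=2^{-11}g$. The number of types is then bounded by an absolute constant. Suppose that $T$ is large enough that $h_0\le h$, and that $\Gamma\le2$. Then $\tau(h)\le2\tau_*$. Lemma 3.6 with $u=\tau_*\ell/10$, followed by (3.3), gives for large $S$
$$\mathbb P\big(Y\le\tfrac12\big)\le2\,\mathbb P\big(\widehat Y\le\tfrac34\big)\le8\big(\Gamma-1+CT^{-1/120}\big).\tag{3.8}$$

We choose the remaining constants in this order.

- Take $T_1\ge T_0$ so large that $h_0\le h$ for $T\ge T_1$, and that the last term of (3.8), summed over the types, is at most $10^{-4}/2$.
- Take $J$ such that $3T_1^{1/2}\eta^{J/4}\le\eta/200$, and put $T_2=T_1\eta^{-J}$.
- Take $\delta$ so small that $T_2^{2\delta}\le2$, and that $8(T_2^{2\delta}-1)$, summed over the types, is at most $10^{-4}/2$.

All these constants are absolute.

Let $T_1\le T\le T_2$. By (3.8), there is an event $G_s$ of probability at least $1-10^{-4}$ on which every type has cost at least $\tau_*g/2$. On $G_s$, for large $S$, the sum of $Z(\mathcal T)$ over all types is at most $e^{-\tau_*g/3}\le1/2$. Let $\mathcal L_s$ be the family of walks in $\Lambda_s$ that are not $g$-small. By Lemma 3.2,
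$$U_s\le2V^4\quad\text{and}\quad Z(\mathcal L_s)\le2e^{-\tau_*g/3}\,V^4\qquad\text{on }G_s.\tag{3.9}$$

The first inequality and (3.4) give $\sigma(s)\le\eta^{-1/4}\sigma(\eta s)$; the lower cutoff $t_s$ is harmless, since $t_s\le\eta^{-1/4}t_{\eta s}$ for large $s$. Apply this $J$ times, starting from $s=S/T_1$, and then use (3.7) with $T=T_2$. At $s=S/T_1$ we obtain
$$\sigma(s)\le3\,\tau_*S\,T_1^{-1/2}\eta^{J/4}\le\frac{\tau_*g}{100}.\tag{3.10}$$

**Step 3: contradiction with the definition of $\kappa$.** Keep $s=S/T_1$, and put $\theta=1/(4\sigma(s))$. On $G_s$ use (3.9), and on its complement use the Cauchy–Schwarz inequality. With (3.10) and Lemma 3.3, this gives
$$\mathbb EZ(\mathcal L_s)^\theta\le2e^{-\theta\tau_*g/3}\,\mathbb EU_s^{4\theta}+10^{-2}\big(\mathbb EU_s^{2\theta}\big)^{1/2}\le16e^{-100/12}+10^{-2}\sqrt8\le\frac1{20}.$$

Tile the plane by squares of side $s/4$. Cut a walk of $\mathcal S_m$ each time it first reaches $\ell^\infty$-distance $s/4$ from the previous cut point. Each piece lies in a translate of $\Lambda_s$ determined by the tile in which it starts, and it ends in one of nine tiles. Each complete piece belongs to the corresponding translate of $\mathcal L_s$. There are at least $m/(s+1)^2-1$ complete pieces, followed by one remainder.

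Sum over the sequences of tiles, using the subadditivity of $z\mapsto z^\theta$ and Lemma 3.1(b):
$$\mathbb EZ(\mathcal S_m)^\theta\le8\sum_{k\ge m/(s+1)^2-1}\Big(\frac9{20}\Big)^k .$$
By Jensen's inequality, $\limsup_m m^{-1}\mathbb E\log Z(\mathcal S_m)<0$. This contradicts Lemma 2.3(2).

Hence $s^\delta\tau(s)$ is bounded along the powers of $2$. Since $\tau$ is monotone, the theorem follows. ∎

## 4 Application: superdiffusivity

We now assume $\nu(\{M\})<1/2$. Put
$$\varepsilon=\delta/250,\qquad r=\lceil n^{1/2+\varepsilon}\rceil,\qquad K=\lceil n^\varepsilon\rceil,$$
and take $n$ large. Let $\mathcal C_m^j$ be the family of walks of $\mathcal H_m$ contained in $[-r,r]^2$, translated by $(jr,0)$. The variables $B_j=\log Z(\mathcal C_n^j)$, for $0\le j\le K$, are i.i.d.

### 4.1 Fluctuations of the confined free energy

**Lemma 4.1.** *If $\mathbb P(B_0\ge q)\ge1/n$, then*$$\mathbb P\big(B_0\ge q+c_\nu n/r\big)\ge c_\nu\,\mathbb P(B_0\ge q)^2 .$$

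*Proof.* Choose $\lambda>0$ such that $\nu((M-2\lambda,M])<1/2$, and call an edge *low* if $\omega_e\le M-2\lambda$. The other edges form a subcritical bond percolation, since $p_c(\mathbb Z^2)=1/2$ [14]. By Kesten's estimate [15, Proposition 5.8], the event $G$ that every walk of $\mathcal S_n$ contains at least $c_\nu n$ low edges has probability at least $1-C_\nu e^{-c_\nu n}$.

Define $\tilde\omega$ as follows. Each low edge of $[-r,r]^2$, independently with probability $1/r$, receives a new weight with law $\nu(\,\cdot\mid(M-\lambda,M])$. The law of each $\tilde\omega_e$ has a density $1+O(1/r)$ with respect to $\nu$. There are $O(r^2)$ edges in the box, so the density of the law of $\tilde\omega$ has second moment at most $C_\nu$. By the Cauchy–Schwarz inequality, every event $A$ satisfies
$$\mathbb P(\omega\in A)\ge c_\nu\,\mathbb P(\tilde\omega\in A)^2.\tag{4.1}$$

In the Gibbs case, let $p_e$ be the probability that $e$ is used under the Gibbs measure on $\mathcal C_n^0$ in the medium $\omega$. In the greedy case, let $p_e$ be the indicator that $e$ lies on a chosen maximizer in $\mathcal C_n^0$. By convexity,
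$$B_0(\tilde\omega)\ge B_0(\omega)+\sum_ep_e\,(\tilde\omega_e-\omega_e).$$
Given $\omega\in G$, the terms of this sum are independent and lie in $[0,M]$, and the sum has mean at least $c_\nu n/r$. This mean tends to infinity. By Chebyshev's inequality, the sum exceeds half its mean with probability at least $1/2$. Hence
$$\mathbb P\big(B_0(\tilde\omega)\ge q+c_\nu n/r\big)\ge\tfrac14\,\mathbb P(B_0\ge q),$$
and (4.1) concludes the proof. ∎

### 4.2 Proof of Theorem 2.1

Let $p=n^{-\varepsilon/4}$, and choose $q$ with $\mathbb P(B_0>q)\le p\le\mathbb P(B_0\ge q)$. By Lemma 4.1, with probability at least $1-p-\exp(-c_\nu Kp^2)$, there is an index $j\in\{1,\dots,K\}$ such that
$$B_j\ge B_0+c_\nu\,n/r.\tag{4.2}$$

Let $h=\lceil n^{1/50}\rceil$, and consider the $K$ successive $h$-roads of length $r$ along the positive axis. Let $R$ be the sum of the positive parts of their costs. By Theorem 2.2, $\mathbb ER\le C_\nu h^{-\delta}Kr$. So, with probability at least $1-n^{-\varepsilon}$,
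$$R\le C_\nu\,n^{1/2+3\varepsilon-\delta/50}=C_\nu\,n^{1/2-2\varepsilon}.\tag{4.3}$$

Assume that (4.2), (4.3) and the event of Lemma 2.3(3) hold. The first $j$ roads form a family of strict bridges from $0$ to $(jr,0)$. This family has cost at most $R$, and its walks have at most $2hKr\le n^{0.55}$ steps. So, for some $t\le n^{0.55}$, its $t$-step members have cost at most $R+\log n$. Any of them followed by a walk of $\mathcal C^j_{n-t}$ belongs to $\mathcal H_n$. Thus
$$\log Z(\mathcal H_n)\ge\log Z(\mathcal C_{n-t}^j)-R-\log n .$$
On the other hand, removing the last $t$ steps from the walks of $\mathcal C_n^j$ and using Lemma 2.3(3) gives
$$B_j\le\log Z(\mathcal C_{n-t}^j)+C_\nu n^{0.44}\log n .$$
Since $n/r$ is of order $n^{1/2-\varepsilon}$, we conclude that
$$\log Z(\mathcal H_n)\ge\log Z(\mathcal C_n^0)+n^{1/2-2\varepsilon}.$$
In the Gibbs case, this is the required bound on $\mathsf P_{n,\omega}(\mathcal C_n^0)=Z(\mathcal C_n^0)/Z(\mathcal H_n)$. In the greedy case, it shows that no maximizer belongs to $\mathcal C_n^0$. ∎

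## 5 Appendix

### 5.1 Proof of Lemma 3.1

(a) For $a\le a'$ and $b\le b'$, we have
$$\phi(a\oplus b)+\phi(a'\oplus b')\le\phi(a\oplus b')+\phi(a'\oplus b).\tag{5.1}$$
For a sum this follows from concavity, and for a maximum it follows from monotonicity.

Replace the arguments of the $f_i$ by those of $\omega'$, one edge at a time. When treating the edge $e$, condition on all the weights other than $\omega_e$ and $\omega'_e$, and split the indices according to whether $\omega_e$ is an argument of $u_i$. The argument of $\phi$ is then $A(\omega_e)\oplus B(\omega_e)$ before the replacement and $A(\omega_e)\oplus B(\omega'_e)$ after it, where $A$ and $B$ are nondecreasing. Symmetrizing in $\omega_e,\omega_e'$ and using (5.1) shows that the expectation does not decrease.

(b) Apply (a) with $\phi(u)=u^\theta$. The index is $\gamma^1$, the function $u$ is $w(\gamma^1)$, and $f$ is the total weight of the remaining walks. Then drop the constraint that these walks avoid $\gamma^1$, and use induction.

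(c) Let $Z_k^*$ be the contribution of sequences of at most $k$ walks. Single out the first walk, and apply (a) to $u\mapsto\phi(1+u)$. This gives
$$\mathbb E\phi(Z_k^*)\le\mathbb E\phi\big(1+Z_1Z_{k-1}^*\big),$$
where $Z_1$ is independent of $Z_{k-1}^*$. Given $Z_1$, the function $u\mapsto\phi(1+Z_1u)$ is again bounded, concave and nondecreasing. The claim follows by induction on $k$. ∎

### 5.2 Proof of Lemma 3.2

Suppose the abscissa of the walk varies by at least $g$. The portion between a leftmost and a rightmost vertex is a bridge of span at least $g$. Removing it leaves two parts, each having an endpoint at which its abscissa is extremal.

If the abscissa of such a part varies by at least $g$, cut off the portion from this endpoint to a vertex with the opposite extremal abscissa. This portion is a bridge of span at least $g$, and what remains again has an extremal endpoint. Repeating this leaves at most two parts, in each of which the abscissa varies by less than $g$.

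Apply the same procedure to the ordinate of each part. If the abscissa of the original walk varies by less than $g$, apply it directly to the whole walk. At most four $g$-small pieces remain. ∎

### 5.3 Proof of Lemma 2.3

Suppose all walks in $\mathcal W$ have at most $m$ steps. Then $\log Z(\mathcal W)$ is a convex function of the weights, and it is $\sqrt m$-Lipschitz for the Euclidean norm. The concentration inequality for convex Lipschitz functions of bounded independent variables [5, Theorem 6.10] gives
$$\mathbb P\big(\log Z(\mathcal W)>\mathbb E\log Z(\mathcal W)+u\big)\le\exp\Big(-\frac{u^2}{2M_0^2m}\Big).\tag{5.2}$$
By the definition of $\kappa$, we also have $\mathbb E\log Z(\mathcal B_m(y))\le0$.

(1) Say the walks of $\mathcal W$ go from $0$ to $y$ in at most $m$ steps. Concatenating $k$ translates of $\mathcal W$ and using (5.2),
$$k\,\mathbb E\log Z(\mathcal W)\le\log(km)+\mathbb E\max_{j\le km}\log Z(\mathcal B_j(ky))\le C_\nu\sqrt{km\log(2km)}.$$
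Divide by $k$ and let $k\to\infty$.

(2) Concatenation gives $\mathbb E\log Z(\mathcal S_{km})\ge k\,\mathbb E\log Z(\mathcal B_m(y))$. By the definition of $\kappa$, we can make $m^{-1}\mathbb E\log Z(\mathcal B_m(y))$ arbitrarily close to $0$.

(3) Adding one edge before its first vertex turns a rightward bridge into a strict bridge. So the bridges with a given direction, given endpoints and a given length $m$ have $\mathbb E\log Z\le M_0$. By (5.2) and a union bound, with probability at least $1-C_\nu/n$, all such families with $1\le m\le n$ and endpoints in $[-2n,2n]^2$ satisfy
$$\log Z\le C_\nu\sqrt m\log n .$$

Decompose the walks of $x+\mathcal S_t$ by Lemma 3.2, with $g=\lceil t^{2/5}\rceil$. There are $k\le t^{3/5}$ bridges, and each small piece has at most $g^2$ steps. There are at most $n^{C(k+1)}$ choices for the endpoints, lengths and directions of the pieces. By the Cauchy–Schwarz inequality applied to the lengths of the bridges,
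$$\log Z(x+\mathcal S_t)\le C_\nu\Big(g^2+t^{3/5}\log n+\sqrt{t^{3/5}\cdot t}\,\log n\Big)\le C_\nu t^{4/5}\log n .\qquad∎$$
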